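# Standing internal gravity waves in a rectangular tank

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We study the inviscid Boussinesq equations in a rectangular tank near a uniformly stratified state of rest. We prove that the linear standing modes with frequency above half the buoyancy frequency continue to real-analytic time-periodic solutions, for a set of frequencies of density one. Only an explicit countable set of aspect ratios of the mode is excluded. Such waves were previously known through formal expansions and experiments. The problem is completely resonant, because the first time harmonic obeys the equation of a string with Dirichlet conditions. We use a Lyapunov–Schmidt decomposition with an infinite-dimensional Q equation, which is solved together with the P equation. Unlike the semilinear string, the system is quasi-linear and the wave bends its own characteristics. We prescribe their renormalized slope and use the frequency and the labelling of the fluid particles as counterterms.*

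## 1. Introduction

We consider the *Boussinesq equations* in the tank $\mathcal T=[0,\ell_1]\times[0,\ell_2]$,
$$
\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla p=b\,\mathbf e_z,\qquad \partial_tb+\mathbf u\cdot\nabla b=0,\qquad \operatorname{div}\mathbf u=0,\qquad \mathbf u\cdot\mathbf n|_{\partial\mathcal T}=0, \tag{1.1}
$$
near the state of rest $\mathbf u=0$, $b=N^2z$, with $N>0$. Write $\mathbf u=(-\psi_z,\psi_x)$. A linear oscillation with frequency $\omega<N$ satisfies
$$
(N^2-\omega^2)\psi_{xx}-\omega^2\psi_{zz}=0,\qquad \psi|_{\partial\mathcal T}=0. \tag{1.2}
$$
The modes are $\sin\alpha_1x\,\sin\alpha_2z$, where $\alpha_i=\pi n_i/\ell_i$ with $n_i\in\mathbb N$, and their frequency is
$$
\omega_0=\frac N{\sqrt{1+\mu}},\qquad \mu=\frac{\alpha_2^2}{\alpha_1^2}. \tag{1.3}
$$
All the multiples $(j\alpha_1,j\alpha_2)$ have the same frequency, and the frequencies are dense in $[0,N]$. We ask whether the modes continue to time-periodic solutions of (1.1).

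Formal expansions of these standing waves go back to Thorpe [20], who also studied them in the laboratory; see also [17], [18]. To our knowledge their existence has not been proved. Travelling waves are simpler, since in a moving frame they can be obtained from a linear equation [15]. The linear problem (1.2) in general domains is governed by the dynamics of its characteristics [12], [16], [6], [7], [11]. The nonlinear instability of plane waves, with small viscosity, was recently proved in [5].

For waves on the *surface* of a homogeneous fluid, standing solutions were constructed by Plotnikov and Toland [19] and by Alazard and Baldi [1]. The completely resonant case of infinite depth is due to Iooss, Plotnikov and Toland [10]. Those problems reduce to equations in one space variable, which is not the case for (1.1).

Equation (1.2) is the equation of a string, with $z$ in the role of time. For the completely resonant semilinear string, periodic solutions were first found for sets of frequencies of measure zero [14], [3], and then for sets of large measure by Gentile, Mastropietro and Procesi [8] and by Berti and Bolle [4]. We follow the strategy of [8], which has three ingredients:

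- the resonant (Q) and non-resonant (P) equations are solved together, around a non-degenerate solution of the infinite-dimensional Q equation;
- the renormalized small divisors are prescribed, and counterterms are adjusted to them;
- only the first Mel'nikov conditions are imposed, with an exponent smaller than 2.

A direct application to (1.1) meets two obstacles. First, the time-independent harmonic satisfies the degenerate equation $\psi_{xx}=0$. We remove it by a Lagrangian formulation in which the buoyancy of a particle is tied to its mean height. Second, the nonlinearity is of the same order as the linear part, so it deforms the characteristics of (1.2), and no multiplicative counterterm can compensate for this. However, the Lagrangian equations are invariant under all changes of the particle labels. We use this freedom to keep the characteristics straight, with a prescribed Diophantine slope.

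Set
$$
\kappa=\frac{4(3-5\mu)^2}{9(1+\mu)^2}. \tag{1.4}
$$

**Theorem.** *Consider a mode with $\omega_0>N/2$, that is $0<\mu<3$, and assume that*
$$
\kappa\neq2,\qquad \kappa\ne2+2/j^2\quad\text{for all integers }j\ge2. \tag{1.5}
$$
*There are $C>0$ and a measurable set $\mathcal W\subset(0,\omega_0)$ with*
$$
\operatorname{meas}\big([\omega_0-h,\omega_0]\setminus\mathcal W\big)\le Ch^{3/2}\qquad\text{for all small }h>0,
$$
*such that for every $\omega\in\mathcal W$ the system (1.1) has a real-analytic solution of minimal period $2\pi/\omega$. If $\varepsilon>0$ is defined by $\omega_0^2/\omega^2=1+3\varepsilon^2/4$, then in every $C^r$ norm*
$$
\begin{aligned}
\psi&=-\frac{2\varepsilon\omega}{\alpha_1\alpha_2}\sin\omega t\,\sin\alpha_1x\,\sin\alpha_2z+O(\varepsilon^2),\\
b&=N^2z-\frac{2\varepsilon N^2}{\alpha_2}\cos\omega t\,\cos\alpha_1x\,\sin\alpha_2z+O(\varepsilon^2).
\end{aligned} \tag{1.6}
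$$
*Every fluid particle moves periodically, and its buoyancy equals $N^2$ times its mean height.*

The hypotheses hold for all $\mu\in[1/8,7/4]$, where $\kappa<2$. This includes the fundamental mode of a square tank. In every tank, the frequencies of the modes covered by the theorem are dense in $(N/2,N)$.

The distribution of $b$ is conserved by (1.1), so standing waves have to be normalized in some way. The last sentence of the theorem is our normalization, and the coefficient $3/4$ refers to it.

Since the problem is quasi-linear, we replace the tree expansion of [8] by a Newton scheme with an approximate inverse, as in [22]. The weighting of the small divisors in Section 4 comes from [4]. Labelling particles by their mean position is the device of [2]. A foliation with prescribed Diophantine rotation number also appears in [9].

## 2. Lindstedt series expansion

Use the coordinates $x_1=\alpha_1x$, $x_2=\alpha_2z$, take $\omega t$ as the new time $t$, and put $\nu=N^2/\omega^2$, $\nu_0=1+\mu$. Let $X(t,a)$ be the position of the particle with label $a\in\mathbb R^2$. We take $X$ even and $2\pi$-periodic in $t$, and $X-a$ $2\pi$-periodic in $a_1$ and $a_2$.

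A bar denotes the average in $t$, and $\langle\cdot\rangle$ the average in $a$. We write $\{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$ and $\hat y=(y_1,-y_2)$. From now on *even* and *odd* refer to $a\mapsto-a$. We call $X$ *symmetric* if it is real, odd, and $X(t,\hat a)=\widehat{X(t,a)}$.

**Lemma 1.** *Let $X$ be symmetric and analytic, with $DX$ uniformly close to the identity, and suppose that*
$$
\partial_t\{X_1,X_2\}=0,\qquad \mu\{\ddot X_1,X_1\}+\{\ddot X_2,X_2\}=\nu\{\bar X_2,X_2\}. \tag{2.1}
$$
*Then $X$ is the particle motion of an analytic solution of (1.1), in which the particle $a$ has buoyancy $N^2\bar X_2(a)/\alpha_2$.*

*Proof.* Each $X(t,\cdot)$ is a diffeomorphism of $\mathbb R^2$. By symmetry it preserves the lines $x_i\in\pi\mathbb Z$, and hence the tank. The buoyancy is transported by construction, and the first equation gives $\operatorname{div}\mathbf u=0$. The second says that the form $\mu\ddot X_1\,dX_1+(\ddot X_2-\nu\bar X_2)\,dX_2$ is closed. Writing it as $-(\alpha_2/\omega)^2dp$ gives the momentum equation. ∎

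Let $\mathcal H$ be the Banach space of loops $T(t)=\sum T^{[n]}e^{int}\in\mathbb C^2$ with $T(-t)=T(t)$ and norm $\sum(1+|n|)e^{|n|}|T^{[n]}|$. Let $\mathcal H_0$ be the subspace of loops with $\bar T=0$. Define the antisymmetric bilinear map $\Omega_\nu=(\Omega^1,\Omega^2):\mathcal H\times\mathcal H\to\mathcal H_0$ by
$$
\begin{aligned}
\Omega^1(T,S)&=T_1S_2-T_2S_1-\overline{T_1S_2-T_2S_1},\\
\Omega^2(T,S)&=\partial_t^{-2}\big[\mu(\ddot T_1S_1-\ddot S_1T_1)+\ddot T_2S_2-\ddot S_2T_2-\nu(\bar T_2S_2-\bar S_2T_2)\big].
\end{aligned} \tag{2.2}
$$
The bracket has zero average in $t$. The map is bounded, because $\ddot fg-\ddot gf=\partial_t(\dot fg-\dot gf)$. With $U=(X,\nu)$, the system (2.1) reads
$$
E(U):=\Omega_\nu(\partial_1X,\partial_2X)=0. \tag{2.3}
$$
By antisymmetry $E(U)$ is a divergence, so $\langle E(U)\rangle=0$ for all $U$.

For functions on $\mathbb T^2$ with values in a Banach space we use the norms
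$$
\|f\|_{s,r}=\sum_{k\in\mathbb Z^2}(1+|k|)^re^{s|k|}|f_k|,\qquad |k|=|k_1|+|k_2|,\qquad \|f\|_s=\|f\|_{s,0}.
$$
They are submultiplicative. Hence a map holomorphic near a point acts holomorphically on the functions close to that point in these norms, uniformly in $s$. For a difference of pairs $U$ we add $|\delta\nu|$ to the norm of $\delta X$.

Let $A(T)$ be the restriction of $\Omega_\nu(T,\cdot)$ to $\mathcal H_0$. The derivative of $E$ in a direction $\eta:\mathbb T^2\to\mathcal H_0$ is
$$
\mathcal L\eta=A(\partial_1X)\partial_2\eta-A(\partial_2X)\partial_1\eta=A(\partial_1X)(\partial_2-K\partial_1)\eta,\qquad K=A(\partial_1X)^{-1}A(\partial_2X). \tag{2.4}
$$
Here $K$ is a holomorphic function of $(DX,\nu)$ near $(\mathbb 1,\nu_0)$, since $A(e_1)\eta=(\eta_2,-\mu\eta_1)$ is invertible. At $(\mathbb 1,\nu_0)$ it acts on the $n$-th time harmonic by
$$
K^0\eta=\big(\mu^{-1}(1-\nu_0/n^2)\eta_2,\,-\eta_1\big).
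$$
Write $\mathcal H_0=\mathbb Cr_+\oplus\mathbb Cr_-\oplus\mathcal H_*$, where $r_\pm=(\mp1,1)\cos t$ and $\mathcal H_*$ contains the harmonics $|n|\ge2$. Then $K^0r_\pm=\pm r_\pm$. Since $\nu_0<4$, the restriction $K^0_*$ to $\mathcal H_*$ has imaginary spectrum, and computing the inverse of each $2\times2$ block gives
$$
|(k_2-k_1K^0_*)^{-1}|\le C/|k|,\qquad k\ne0. \tag{2.5}
$$

**Definition 1.** *The simple eigenvalues $\lambda_\pm$ of $K$ close to $\pm1$ are the* characteristic slopes *of $U$.*

They are holomorphic in $(DX,\nu)$; see [13] for the standard facts on Riesz projections used here and below. By (2.2), $E$ and $\lambda_\pm$ are equivariant under the symmetries. In particular, for symmetric $X$ and real $\nu$ they are real and even, and
$$
E(\hat a)=\widehat{E(a)},\qquad \lambda_-(a)=-\lambda_+(\hat a).
$$
The shift $\mathsf T:t\mapsto t+\pi$ commutes with $\Omega_\nu$, so it conjugates $K$ and leaves $\lambda_\pm$ unchanged.

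**Lemma 2.** *Under a change of labels $X\mapsto X\circ\Psi$, $E$ transforms as a density and the line fields spanned by $\partial_2-\lambda_\pm\partial_1$ are pulled back by $\Psi$. In particular, for a time-independent vector field $\tau$,*
$$
\begin{aligned}
DE[\tau\cdot\nabla X]&=\partial_1(\tau_1E)+\partial_2(\tau_2E),\\
D\lambda_\pm[\tau\cdot\nabla X]&=\tau\cdot\nabla\lambda_\pm+(\partial_2-\lambda_\pm\partial_1)\tau_1+\lambda_\pm(\partial_2-\lambda_\pm\partial_1)\tau_2.
\end{aligned} \tag{2.6}
$$

*Proof.* Antisymmetry gives $E(X\circ\Psi)=\det D\Psi\;E(X)\circ\Psi$. A number $\lambda$ is in the spectrum of $K$ exactly when $A(\partial_2X-\lambda\partial_1X)$ is not invertible. Thus the new slope $\lambda'$ is determined by the condition that $D\Psi\,(-\lambda',1)$ be parallel to $(-\lambda\circ\Psi,1)$. Differentiating at $\Psi=\mathrm{id}$ gives (2.6). ∎

We first solve (2.3) formally, with the labels $a=\bar X$. Put $X=a+\xi$ with $\xi$ odd and $\bar\xi=0$, and let
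$$
\nu=\nu_0+m_1\varepsilon^2,\qquad m_1=\tfrac34(1+\mu).
$$
Then
$$
A(e_1)^{-1}E=\mathcal M_0\xi+m_1\varepsilon^2\mathcal M'\xi+\mathcal B(\xi,\xi),\qquad \mathcal M_0=\partial_2-K^0\partial_1,
$$
with $\mathcal M'$ linear and $\mathcal B$ symmetric bilinear. On odd functions, the kernel of $\mathcal M_0$ consists of
$$
q=F_+(a_+)\,r_++F_-(a_-)\,r_-,\qquad a_\pm=a_1\pm a_2,\qquad F_\pm\text{ odd}.
$$
Let $\Pi_Q$ be the projection on the modes $e^{ija_\pm}r_\pm$, $j\neq0$, and $\Pi_P$ the projection on the remaining modes with $k\ne0$. On the range of $\Pi_P$ the operator $\mathcal M_0$ has a bounded inverse, by (2.5) and because $k_2\mp k_1$ is an integer.

With $\xi=\varepsilon q+w$ we obtain the equations
$$
\begin{aligned}
\mathrm Q:&\qquad \Pi_Q\big(m_1\varepsilon^2\mathcal M'\xi+\mathcal B(\xi,\xi)\big)=0,\\
\mathrm P:&\qquad \mathcal M_0w=-\Pi_P\big(m_1\varepsilon^2\mathcal M'\xi+\mathcal B(\xi,\xi)\big).
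\end{aligned} \tag{2.7}
$$
The P equation has a unique formal solution $w=\varepsilon^2w_2(q)+\dots$, with $w_2=-\mathcal M_0^{-1}\mathcal B(q,q)$ a second harmonic in time. The Q equation then becomes $\mathcal Q(q)+O(\varepsilon)=0$, where
$$
\mathcal Q(q)=\Pi_Q\big(m_1\mathcal M'q+2\mathcal B(q,w_2(q))\big).
$$
The next two lemmas are proved in Appendices A1 and A2. They are the only places where (1.5) is used.

**Lemma 3.** *The function*
$$
q_0=\sin a_+\,r_+-\sin a_-\,r_-=2\cos t\,(-\sin a_1\cos a_2,\ \cos a_1\sin a_2)
$$
*solves $\mathcal Q(q_0)=0$. The operator $D\mathcal Q(q_0)$ is a bijection from odd to even trigonometric polynomials in the range of $\Pi_Q$, and $\|q\|_0\le C\|D\mathcal Q(q_0)q\|_0$.*

Hence (2.7) has a unique odd formal solution $\xi=\varepsilon q_0+\varepsilon^2\xi_2+\dots$ whose coefficients are trigonometric polynomials. By uniqueness it is symmetric and satisfies $\xi(-\varepsilon)=\mathsf T\xi(\varepsilon)$. So $\xi_2=w_2(q_0)$, and the slopes are even in $\varepsilon$:
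$$
\lambda_+=1+\sum_{j\ge1}\varepsilon^{2j}\lambda^{(j)}.
$$

**Lemma 4.** *The average of $\lambda^{(1)}$ along each line $a_+=\mathrm{const}$ equals $\sigma_2=m_1(\kappa-2)/4\mu\ne0$.*

We now pass to labels in which the slopes are constant. For a given function $\sigma(\varepsilon)$, set
$$
\mathcal F(U,\varepsilon)=(E,\Gamma_+,\Gamma_-),\qquad \Gamma_\pm=\lambda_\pm\mp\sigma(\varepsilon). \tag{2.8}
$$

**Lemma 5.** *For each $M\ge4$ there are a real even polynomial $\sigma(\varepsilon)=1+\sigma_2\varepsilon^2+\dots$ and a symmetric pair $U^M=(X^M,\nu_0+m_1\varepsilon^2)$ with the following properties. The function*
$$
X^M-a=\varepsilon q_0+\varepsilon^2(\xi_2+\tau^{(2)})+\dots
$$
*is a polynomial in $\varepsilon$ with trigonometric polynomial coefficients, and $\tau^{(2)}$ does not depend on $t$. In the norm $\|\cdot\|_{1,20}$, the function $\mathcal F(U^M(\varepsilon),\varepsilon)$ is $O(\varepsilon^{M+1})$ and its derivative in $\varepsilon$ is $O(\varepsilon^M)$.*

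*Proof.* We look for a formal first integral $\theta_+=a_1+\sigma a_2+y$ of $\partial_2-\lambda_+\partial_1$, with $y=\sum_{j\ge1}\varepsilon^{2j}y_j$ odd and $\sigma=1+\sum_{j\ge1}\sigma_{2j}\varepsilon^{2j}$. At order $\varepsilon^{2j}$ we need
$$
(\partial_2-\partial_1)y_j=\lambda^{(j)}-\sigma_{2j}+\sum_{i=1}^{j-1}\lambda^{(i)}\partial_1y_{j-i}.
$$
This is solvable if the right side has zero average on the lines $a_+=\mathrm{const}$. It then determines $y_j$ up to an odd function $\tilde y_j(a_+)$.

For $j=1$ the condition is Lemma 4. For $j\ge2$ the free function $\tilde y_{j-1}$ contributes $\sigma_2\tilde y_{j-1}'$ to the average. So the condition determines $\sigma_{2j}$ and the trigonometric polynomial $\tilde y_{j-1}$.

Put $\theta_-(a)=\theta_+(\hat a)$ and define new labels by $a_1'\pm\sigma a_2'=\theta_\pm$. This change is symmetric and equals the identity up to $O(\varepsilon^2)$. By Lemma 2, in the new labels $E=0$ and $\lambda_\pm=\pm\sigma$ as formal series. Truncate at order $M$. The estimates follow because $\mathcal F(U^M(\varepsilon),\varepsilon)$ is holomorphic in $\varepsilon$. ∎

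From now on $\varepsilon\in I=[\varepsilon_0/2,\varepsilon_0]$, with $\varepsilon_0$ small. The constants $C,c>0$ may depend on $\mu$ and $M$, but not on $\varepsilon_0$, $s$ or $U$. For a family defined on a subset of $I$, the norm $\|\cdot\|^{\rm Lip}$ is the supremum of the norm plus the Lipschitz constant in $\varepsilon$.

**Definition 2.** *A pair $(U,\varepsilon)$ is* admissible at width $s\in[1/2,1]$ *if $U$ is symmetric, $\|U-U^M(\varepsilon)\|_{s,20}\le\varepsilon_0^4$, and*
$$
|k_2-\sigma(\varepsilon)k_1|\ge\tfrac14|k|^{-3/2}\qquad\text{whenever }k_1\ne k_2. \tag{2.9}
$$
*A family $U(\varepsilon)$ of such pairs is* admissible *if moreover $\|U-U^M\|^{\rm Lip}_{s,20}\le\varepsilon_0^4$.*

To each admissible pair we shall attach *renormalized divisors* $\tilde d_k$, defined in (4.3) for $k$ in a set $S\subset\mathbb Z^2$. The first Mel'nikov conditions are
$$
|\tilde d_k|\ge\tfrac18|k|^{-3/2}\qquad\text{for all }k\in S\text{ with }|k_1|\ne|k_2|. \tag{2.10}
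$$
The proof of the theorem has two steps. The first occupies Sections 3 to 5, and the second Section 6.

**Proposition 1.** *There is an exponent $\gamma\in\mathbb N$, independent of $M$, such that the following holds for $\varepsilon_0$ small. Let $U$ be an admissible family at width $s$ satisfying (2.10), let $1/2\le s'<s$, and put*
$$
\delta=\|\mathcal F(U)\|_s^{\rm Lip},\qquad \Theta=C\big(\varepsilon_0(s-s')\big)^{-\gamma}.
$$
*If $\Theta\delta\le\varepsilon_0^4$, there is a symmetric family $U'$, on the same set of parameters, with*
$$
\|U'-U\|^{\rm Lip}_{s',20}\le\Theta\delta,\qquad \|\mathcal F(U')\|^{\rm Lip}_{s'}\le\Theta\delta^2 .
$$

**Proposition 2.** *Let $M=\gamma+6$ and let $\varepsilon_0$ be small. There are a closed set $\mathcal E\subset I$ with $\operatorname{meas}(I\setminus\mathcal E)\le C\varepsilon_0^2$ and a family $U(\varepsilon)$, $\varepsilon\in\mathcal E$, admissible at width $1/2$, such that $\mathcal F(U(\varepsilon),\varepsilon)=0$.*

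## 3. The linearized operator: reduction to constant slopes

In this section and the next, $(U,\varepsilon)$ is admissible at width $s$. In particular $\|\Gamma_\pm\|_{s,19}\le C\varepsilon^4$.

We begin by transferring the non-degeneracy of the Q equation to $\mathcal L$. The resulting estimate loses derivatives, and will be used only for finitely many modes.

**Lemma 6.** *For odd $\eta:\mathbb T^2\to\mathcal H_0$ one has $\varepsilon^2\|\eta\|_0\le C\big(\|\mathcal L\eta\|_{0,2}+\varepsilon^3\|\eta\|_{0,3}\big)$.*

*Proof.* Write
$$
\mathcal M=A(e_1)^{-1}\mathcal L=\mathcal M_0+\varepsilon\mathcal M_1+\varepsilon^2\mathcal M_2+O(\varepsilon^3),
$$
where all terms are first-order operators. We have $\mathcal M_1=2\mathcal B(q_0,\cdot)$, which changes the parity of the time harmonics, so $\Pi_Q\mathcal M_1\Pi_Q=0$. Also $\mathcal M_2=m_1\mathcal M'+2\mathcal B(\xi_2,\cdot)+\mathcal M_2^\tau$, where the last term comes from $\tau^{(2)}$. The transformation law of $E$ in Lemma 2 gives
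$$
\mathcal M_2^\tau\eta=\sum_i\partial_i(\tau^{(2)}_i\mathcal M_0\eta)-\mathcal M_0(\tau^{(2)}\cdot\nabla\eta),
$$
so $\Pi_Q\mathcal M_2^\tau\Pi_Q=0$. Differentiating the definition of $\mathcal Q$, we find
$$
\Pi_Q\big(\mathcal M_2-\mathcal M_1\mathcal M_0^{-1}\Pi_P\mathcal M_1\big)\Pi_Q=D\mathcal Q(q_0).
$$

Split $\eta=\eta_Q+\eta_P$. The P projection of $\mathcal M\eta$ gives, for $r\le2$,
$$
\|\eta_P\|_{0,r}\le C\big(\|\mathcal M\eta\|_{0,r}+\varepsilon\|\eta\|_{0,r+1}\big).
$$
Inserting this bound in the same equation gives
$$
\|\eta_P+\varepsilon\mathcal M_0^{-1}\Pi_P\mathcal M_1\eta_Q\|_{0,1}\le C\big(\|\mathcal M\eta\|_{0,2}+\varepsilon^2\|\eta\|_{0,3}\big).
$$
The Q projection now yields
$$
\varepsilon^2\|D\mathcal Q(q_0)\eta_Q\|_0\le C\big(\|\mathcal M\eta\|_{0,2}+\varepsilon^3\|\eta\|_{0,3}\big).
$$
Lemma 3 and the bound on $\eta_P$ complete the proof. ∎

Let $V_\pm=\partial_2\mp\sigma\partial_1$, with symbol $id_\pm(k)$, where $d_\pm(k)=k_2\mp\sigma k_1$. We call $k\neq0$ *resonant* for $V_\pm$ if $k_2=\pm k_1$. By Lemma 4 and (2.9),
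$$
|d_\pm(k)|\ge c\varepsilon^2|k|\quad(k\text{ resonant}),\qquad |d_\pm(k)|\ge\tfrac14|k|^{-3/2}\quad(k\ne0\text{ not resonant}). \tag{3.1}
$$
We write operators on $\mathcal H_0$ in blocks, with indices $+,-,*$. When two admissible pairs are compared, we put $\Delta=\|U-U'\|_{s,20}+|\varepsilon-\varepsilon'|$.

**Lemma 7.** *There are even functions $\beta_\pm$ and $\mathcal G$, with $\|\beta_\pm\|_{s,16}+\|\mathcal G-\mathbb 1\|_{s,16}\le C\varepsilon$, such that*
$$
\mathcal L\mathcal G=B(\mathcal N+\mathcal R),\qquad B=A(\partial_1X)\mathcal G, \tag{3.2}
$$
*where*
$$
\begin{aligned}
\mathcal N&=\partial_2-\operatorname{diag}(\sigma,-\sigma,K_*)\,\partial_1+W,\\
\mathcal R&=-\operatorname{diag}\big(\Gamma_+(\partial_1+\partial_1\beta_+),\ \Gamma_-(\partial_1+\partial_1\beta_-),\ 0\big).
\end{aligned}
$$
*The function $K_*$ is even, $W$ is odd, and*
$$
\|K_*-K^0_*\|_{s,16}+\|W\|_{s,16}\le C\varepsilon,\qquad W_{++}=W_{--}=0,\qquad \|W_{\pm\mp}\|_{s,16}\le C\varepsilon^2. \tag{3.3}
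$$
*For two admissible pairs, the differences of $\beta_\pm$ and $\mathcal G$ in $\|\cdot\|_{s,13}$ are at most $C\varepsilon_0^{-2}\Delta$, and those of $K_*$ and $W$ are at most $C\varepsilon_0^{-1}\Delta$.*

*Proof.* Let $\pi_\iota$ and $\pi_\iota^0$, $\iota\in\{+,-,*\}$, be the Riesz projections of $K$ and $K^0$, and put $G=\sum\pi_\iota\pi_\iota^0$. This is a holomorphic function of $(DX,\nu)$, it equals $\mathbb 1$ at $(\mathbb 1,\nu_0)$, and $G^{-1}KG=\operatorname{diag}(\lambda_+,\lambda_-,K_*)$. Hence
$$
G^{-1}(\partial_2-K\partial_1)G=\partial_2-\operatorname{diag}(\lambda_+,\lambda_-,K_*)\partial_1+W^0,\qquad W^0=G^{-1}(\partial_2G-K\partial_1G).
$$
The function $W^0$ is odd and is $O(\varepsilon)$ in $\|\cdot\|_{s,18}$. Since $\mathsf Tq_0=-q_0$, its term of order $\varepsilon$ anticommutes with $\mathsf T$. As $\mathsf Tr_\pm=-r_\pm$, it follows that $W^0_{\pm\mp}=O(\varepsilon^2)$.

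We claim that the resonant part of $W^0_{++}$ is $O(\varepsilon^3)$. Let $\varphi_+$ be the coordinate along $r_+$, and put $\rho=Gr_+$, $\varphi=\varphi_+G^{-1}$. Then $W^0_{++}=\varphi(\partial_2-\lambda_+\partial_1)\rho$. Since $\lambda_+=1+O(\varepsilon^2)$,
$$
W^0_{++}=(\partial_2-\partial_1)(\varphi_+\rho)+\varepsilon^2\varphi^{(1)}(\partial_2-\partial_1)\rho^{(1)}+O(\varepsilon^3).
$$
The first term has no resonant part. The first-order coefficients $\varphi^{(1)}$ and $\rho^{(1)}$ are linear in $Dq_0$, so they are combinations of $\cos a_+$ and $\cos a_-$. The second term is therefore a combination of $\cos a_+\sin a_-$ and $\sin2a_-$, and it has no resonant part either. The same argument applies to $W^0_{--}$.

The functions $W^0_{\pm\pm}$ have zero mean because they are odd. By (3.1), $\beta_\pm=-V_\pm^{-1}W^0_{\pm\pm}$ is even and is $O(\varepsilon)$ in $\|\cdot\|_{s,16}$. Put $e^\beta=\operatorname{diag}(e^{\beta_+},e^{\beta_-},\mathbb 1)$ and $\mathcal G=Ge^\beta$. Let $W$ be $e^{-\beta}W^0e^\beta$ with its $++$ and $--$ entries deleted. This gives (3.2) and (3.3).

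Finally, the differences of $G$, $K_*$ and $W^0$ are $O(\Delta)$, and
$$
V_\pm(\beta_\pm-\beta'_\pm)=-(W^0_{\pm\pm}-W^{0\prime}_{\pm\pm})\pm(\sigma-\sigma')\partial_1\beta'_\pm .
$$
So (3.1) gives the bound on $\beta_\pm-\beta'_\pm$. The other bounds follow, using $W^0=O(\varepsilon)$ for $W$. ∎

## 4. The linearized operator: the small divisors

Let $\Pi$ remove the average in $a$. We invert $\Pi\mathcal N$ on odd functions. For matrices indexed by $\mathbb Z^2\setminus\{0\}$, with operator entries, put
$$
|Y|_{s,r}=\sum_l(1+|l|)^re^{s|l|}\sup_{k-k'=l}|Y_{kk'}|.
$$
This norm is submultiplicative, and it bounds the operator norm of $Y$ in $\|\cdot\|_{s,r'}$ for $0\le r'\le r$. With $\mathsf D=\operatorname{diag}|k|$ we have $|\mathsf DY\mathsf D^{-1}|_{s,r}\le|Y|_{s,r+1}$.

Consider the cones
$$
S_\pm=\{k\ne0:|k_2\mp k_1|\le|k|/4\},\qquad S=S_+\cup S_- .
$$
Since $|k|=\max(|k_1+k_2|,|k_1-k_2|)$, we have
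$$
|k-k'|\ge\tfrac34\max(|k|,|k'|)\qquad(k\in S_+,\ k'\in S_-). \tag{4.1}
$$
The *singular components* are $e^{ik\cdot a}r_\pm$ with $k\in S_\pm$. They are indexed by $S$, and we write $d_k=d_\pm(k)$ for $k\in S_\pm$. The index $\mathrm e$ refers to all the other components with $k\ne0$, on which $\mathcal N$ is elliptic.

**Lemma 8.** *The block $\mathcal N_{\rm ee}$ is invertible, with $|\mathsf D\mathcal N_{\rm ee}^{-1}|_{s,16}\le C$. Its Schur complement has the form*
$$
\mathcal S=\operatorname{diag}(id_k)+R,\qquad |\mathsf DR|_{s,15}\le C\varepsilon^2. \tag{4.2}
$$
*For two admissible pairs, $|R_{kk}-R'_{kk}|\le C\Delta/|k|$.*

*Proof.* Let $\mathcal D$ be the restriction of $\partial_2-\operatorname{diag}(\sigma,-\sigma,K^0_*)\partial_1$ to the elliptic components. By (2.5) and the definition of the cones, $\mathsf D\mathcal D^{-1}$ is bounded. By (3.3), $|(\mathcal N_{\rm ee}-\mathcal D)\mathcal D^{-1}|_{s,16}\le C\varepsilon$. A Neumann series gives the first claim.

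Only $W$ couples the two groups of components, so
$$
R=W_{SS}-W_{S\rm e}\,\mathcal N_{\rm ee}^{-1}\,W_{{\rm e}S}.
$$
The second term satisfies the bound in (4.2), by the first claim. The first term contains only $W_{\pm\mp}$, which links $S_+$ to $S_-$. It satisfies the bound by (3.3) and (4.1).

Only the second term contributes to the diagonal. Its difference is estimated by Lemma 7 and the resolvent identity for $\mathcal N_{\rm ee}^{-1}$. Each resulting term has one factor $O(\varepsilon_0^{-1}\Delta)$ and at least one factor $O(\varepsilon_0)$. ∎

The renormalized divisors are defined by
$$
\tilde d_k=d_k-iR_{kk},\qquad k\in S. \tag{4.3}
$$
Let $J$ be a large constant, to be fixed before $\varepsilon_0$. Let $S_0$ be the finite set of resonant $k\in S$ with $|k|\le J$, and put $S_1=S\setminus S_0$. The next lemma says that two nearby divisors cannot both be very small. This is why no second Mel'nikov condition on the $\tilde d_k$ is needed.

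**Lemma 9.** *Assume (2.10) and put $g_k=\varepsilon^{-2}|k||\tilde d_k|$. For $J$ large and $\varepsilon_0\le1/J$, and with $c$ independent of $J$,*
$$
g_k\ge cJ^2|k|^{-1/2},\qquad g_kg_{k'}\ge cJ^2(1+|k-k'|)^{-4}\qquad(k,k'\in S_1,\ k\ne k').
$$

*Proof.* For resonant $k$, (3.1) and (4.2) give $g_k\ge c|k|^2-C$. For the other $k$, (2.10) gives $g_k\ge\varepsilon^{-2}|k|^{-1/2}/8$. This proves the first bound.

Fix a large constant $k_0$, independent of $J$. If $|k|\le k_0$ or $|k|\le|k-k'|^4$, then $|k|$ and $|k'|$ are at most $C(1+|k-k'|)^4$, and the second bound follows from the first.

Otherwise $|k'|$ is comparable to $|k|$, and by (4.1) both points lie in the same cone $S_\pm$. By (3.1) and (4.2),
$$
|\tilde d_k-\tilde d_{k'}|\ge|d_\pm(k-k')|-C\varepsilon^2|k|^{-1}\ge c\varepsilon^2|k|^{-3/8}-C\varepsilon^2|k|^{-1}\ge c'\varepsilon^2|k|^{-3/8}.
$$
So one of $g_k,g_{k'}$ is at least $c|k|^{5/8}$, while the other is at least $cJ^2|k|^{-1/2}$. ∎

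**Lemma 10.** *Assume (2.10). For every even $f$ with $\langle f\rangle=0$, the equation $\Pi\mathcal Nw=f$ has a unique odd solution, and*
$$
\|w\|_{s',r}\le C\varepsilon^{-2}\|f\|_{s',r+2}\qquad(0\le s'\le s,\ 0\le r\le3). \tag{4.4}
$$

*Proof.* We first invert the block $\mathcal S_{11}$ of $\mathcal S$ on $S_1$. Write
$$
\mathcal S_{11}=|\tilde d|^{1/2}(\mathcal U+\tilde R)|\tilde d|^{1/2},
$$
where $\mathcal U$ is diagonal with entries of modulus one and $\tilde R$ has zero diagonal. By Lemma 9,
$$
|\tilde R_{kk'}|=\frac{(|k||k'|)^{1/2}|R_{kk'}|}{\varepsilon^2(g_kg_{k'})^{1/2}}\le\frac CJ\,(1+|k-k'|)^{5/2}\,\frac{|k||R_{kk'}|}{\varepsilon^2}.
$$
Thus $|\tilde R|_{s,12}\le C/J$. Fix $J$ so that this is at most $1/2$; constants may now depend on $J$. Since $|\tilde d_k|^{-1}\le C\varepsilon^{-2}|k|^{3/2}$ on $S_1$, a Neumann series gives
$$
\|\mathcal S_{11}^{-1}f\|_{s',r}\le C\varepsilon^{-2}\|f\|_{s',r+2}. \tag{4.5}
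$$

It remains to invert the finite matrix
$$
Z=\mathcal S_{00}-R_{01}\mathcal S_{11}^{-1}R_{10}.
$$
The operator $\mathcal N$ exchanges odd and even functions, and our index sets are invariant under $k\mapsto-k$. So $Z$ maps odd vectors on $S_0$ to even vectors on $S_0$. These two spaces have the same dimension.

Let $y$ be an odd vector on $S_0$. Extend it to an odd function $w$ by
$$
w_1=-\mathcal S_{11}^{-1}R_{10}y,\qquad w_{\rm e}=-\mathcal N_{\rm ee}^{-1}W_{{\rm e}S}(y+w_1).
$$
Then $\Pi\mathcal Nw=Zy$, and $\|w\|_{0,3}\le C|y|$ by (4.2) and (4.5). For $\eta=\mathcal Gw$, formula (3.2) gives
$$
\mathcal L\eta=B(Zy+v+\mathcal Rw)
$$
with a constant vector $v$. Now $\langle\mathcal L\eta\rangle=0$, and $\langle B\rangle=A(e_1)+O(\varepsilon)$ is invertible. Hence $|v|\le C(|Zy|+\|\mathcal Rw\|_0)$. Since $\Gamma_\pm=O(\varepsilon^4)$, we obtain
$$
\|\mathcal L\eta\|_{0,2}\le C\big(|Zy|+\varepsilon^4|y|\big).
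$$
Lemma 6 then gives
$$
\varepsilon^2|y|\le C\varepsilon^2\|\eta\|_0\le C\big(|Zy|+\varepsilon^3|y|\big).
$$
For $\varepsilon_0$ small, $Z$ is therefore invertible and $|Z^{-1}|\le C\varepsilon^{-2}$.

Block elimination, using Lemma 8, (4.5) and $R=O(\varepsilon^2)$, now gives existence, uniqueness and (4.4). ∎

## 5. The counterterms

We prove Proposition 1. Let $U$ be an admissible family at width $s$ satisfying (2.10).

**Definition 3.** *A family $Y(\varepsilon)$ of real-linear operators is* moderate *if there is an exponent $\gamma'$, independent of $M$, such that*
$$
\|Yf\|_{s_2}^{\rm Lip}\le C\big(\varepsilon_0(s_1-s_2)\big)^{-\gamma'}\|f\|^{\rm Lip}_{s_1}\qquad(1/2\le s_2<s_1\le s).
$$

Sums and products of moderate families are moderate. So are derivatives, averages, and multiplication by any of the coefficients in Lemma 7 or by $B^{-1}$.

The families $V_\pm^{-1}$ and $(\Pi\mathcal N)^{-1}$ are moderate as well. The uniform bounds are (3.1) and (4.4). The Lipschitz bounds follow from them, from Lemma 7, and from the identity
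$$
Y(\varepsilon)^{-1}-Y(\varepsilon')^{-1}=Y(\varepsilon)^{-1}\big(Y(\varepsilon')-Y(\varepsilon)\big)Y(\varepsilon')^{-1}.
$$

We call an expression *negligible* if it is a finite sum of terms $Y_1\big((Y_2\mathcal F(U))\,(Y_3f)\big)$, with $Y_1,Y_2,Y_3$ moderate.

**Lemma 11.** *Let $f=(f_E,f_+,f_-)$ have the symmetries of $\mathcal F(U)$, with $\langle f_E\rangle=0$. There is a symmetric increment $\delta U$, given by a moderate operator applied to $f$, such that $D\mathcal F(U)\delta U-f$ is negligible.*

*Proof.* For even $h$ with zero mean, put $w=(\Pi\mathcal N)^{-1}\Pi B^{-1}h$. By (3.2),
$$
\mathcal L\mathcal Gw=h+B(v+\mathcal Rw)
$$
with $v$ constant. Taking averages gives $v=-\langle B\rangle^{-1}\langle B\mathcal Rw\rangle$. As $\mathcal R$ is linear in $\Gamma_\pm$, the difference $\mathcal L\mathcal Gw-h$ is negligible.

Let $\mathcal Jh$ be the projection of $\mathcal Gw$ on the symmetric functions. Since $\mathcal L$ is equivariant, $\mathcal L\mathcal Jh-h$ is negligible whenever $h$ has the symmetries of $E$. The family $\mathcal J$ is moderate, and $\|\mathcal Jh\|_{0,1}\le C\varepsilon^{-2}\|h\|_{0,3}$.

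Next put $z=(z_E,z_+,z_-)=D\mathcal F(U)\,\partial_\varepsilon U^M$. Differentiating the estimate of Lemma 5 in $\varepsilon$ and using admissibility, we get
$$
z_E=O(\varepsilon^4),\qquad \langle z_E\rangle=0,\qquad z_\pm=\pm\frac{d\sigma}{d\varepsilon}+O(\varepsilon^4)
$$
in $\|\cdot\|_{s,19}$. We look for the increment in the form
$$
\delta U=(\eta+\tau\cdot\nabla X,\,0)+\vartheta\,\partial_\varepsilon U^M,\qquad \eta=\mathcal J(f_E-\vartheta z_E),
$$
with $\vartheta\in\mathbb R$ and $\tau$ independent of $t$. The number $\vartheta$ corrects the frequency, and $\tau$ corrects the labels. By (2.6), the first component of $D\mathcal F(U)\delta U-f$ is negligible as soon as $\vartheta$ and $\tau$ depend moderately on $f$.

Again by (2.6), $D\lambda_\pm[\tau\cdot\nabla X]$ equals $V_\pm(\tau_1\pm\sigma\tau_2)$ plus terms containing $\Gamma_\pm$ or $\nabla\Gamma_\pm$ as a factor. It is thus enough to solve
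$$
V_\pm(\tau_1\pm\sigma\tau_2)=f_\pm-D\lambda_\pm[\eta]-\vartheta z_\pm . \tag{5.1}
$$
The two equations are exchanged by $a\mapsto\hat a$. Their right sides have zero mean if
$$
\vartheta\,\big\langle z_+-D\lambda_+[\mathcal Jz_E]\big\rangle=\big\langle f_+-D\lambda_+[\mathcal Jf_E]\big\rangle .
$$
The coefficient of $\vartheta$ is $2\sigma_2\varepsilon+O(\varepsilon^2)$, and its Lipschitz constant is bounded by a fixed power of $\varepsilon_0^{-1}$. So $\vartheta$ depends moderately on $f$. Applying $V_\pm^{-1}$ to (5.1) gives a symmetric $\tau$ that depends moderately on $f$. ∎

*Proof of Proposition 1.* Apply Lemma 11 with $f=-\mathcal F(U)$ and set $U'=U+\delta U$. A fixed number of derivatives costs a fixed power of $(s-s')^{-1}$, which gives the bound on $U'-U$.

The function $\mathcal F(U')$ is the sum of a negligible expression and the Taylor remainder of $\mathcal F$. The map $\mathcal F$ is holomorphic in $(DX,\nu)$, and $U$ has bounded Lipschitz constant. So the remainder is bounded by $C(\|\delta U\|^{\rm Lip}_{s',1})^2$. Enlarging $\gamma$ and $C$ gives the second bound. Only finitely many moderate families were composed, so $\gamma$ does not depend on $M$. ∎

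## 6. Construction of the set of frequencies

*Proof of Proposition 2.* Let $s_p=\frac12+2^{-p-1}$. Let $\mathcal E_{-1}$ be the set of $\varepsilon\in I$ satisfying (2.9), and put $U_0=U^M$. Given an admissible family $U_p$ on $\mathcal E_{p-1}$ at width $s_p$, let $\mathcal E_p$ be the closed set of $\varepsilon\in\mathcal E_{p-1}$ such that
$$
|\tilde d_k(U_p(\varepsilon),\varepsilon)|\ge\tfrac18(1+2^{-p})|k|^{-3/2}\qquad\text{for all non-resonant }k\in S. \tag{6.1}
$$
On $\mathcal E_p$ we define $U_{p+1}$ by Proposition 1, with $s'=s_{p+1}$.

Let $\delta_p=\|\mathcal F(U_p)\|^{\rm Lip}_{s_p}$. For a suitable $C_1$, the numbers $b_p=C_12^{\gamma(p+1)}\varepsilon_0^{-\gamma}\delta_p$ satisfy
$$
\|U_{p+1}-U_p\|^{\rm Lip}_{s_{p+1},20}\le b_p,\qquad b_{p+1}\le b_p^2 .
$$
By Lemma 5 and the choice of $M$, $b_0\le C\varepsilon_0^6\le\varepsilon_0^5$. By induction $b_p\le\varepsilon_0^{5\cdot2^p}$, so that $\sum b_p\le\varepsilon_0^4$ and all the $U_p$ are admissible. On $\mathcal E=\bigcap\mathcal E_p$ they converge to an admissible family with $\mathcal F=0$.

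We now estimate the excluded set. A non-resonant $k$ can violate (2.9) or (6.1) only if $|d_\pm(k)|<1/2$ at some point of $I$. Since $|\sigma-1|\le C\varepsilon_0^2$, this forces
$$
|k|\ge c\varepsilon_0^{-2},\qquad |k_2\mp k_1|\le C\varepsilon_0^2|k| .
$$
There are at most $C\varepsilon_0^2n$ such points with $|k|=n$. For each of them, Lemmas 4 and 8 give, on $\mathcal E_{p-1}$,
$$
|\tilde d_k(\varepsilon)-\tilde d_k(\varepsilon')|\ge\big(c\varepsilon_0|k|-C|k|^{-1}\big)|\varepsilon-\varepsilon'|\ge c'\varepsilon_0|k|\,|\varepsilon-\varepsilon'|,
$$
and the same holds for $d_k$ on $I$. So at any given step, $k$ excludes a set of diameter at most $C\varepsilon_0^{-1}|k|^{-5/2}$. The points with $|k|\ge n_*$ together exclude a set of measure at most
$$
C\sum_{n\ge n_*}\varepsilon_0n^{-3/2}\le C\varepsilon_0n_*^{-1/2}. \tag{6.2}
$$

For $\mathcal E_{-1}$ and $\mathcal E_0$ we take $n_*=c\varepsilon_0^{-2}$, and (6.2) is $O(\varepsilon_0^2)$.

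Let $p\ge1$. Passing from $U_{p-1}$ to $U_p$ changes $\tilde d_k$ by at most $Cb_{p-1}/|k|$, by Lemma 8. Since (6.1) holds at step $p-1$, it can fail at step $p$ only if $|k|^{1/2}\ge c2^{-p}/b_{p-1}$. By (6.2),
$$
\operatorname{meas}(\mathcal E_{p-1}\setminus\mathcal E_p)\le C\varepsilon_02^pb_{p-1}.
$$
The sum over $p$ is $O(\varepsilon_0^2)$. ∎

*Proof of the Theorem.* For $\varepsilon\in\mathcal E$, Proposition 2 gives an analytic symmetric solution of (2.1), with $X=a+\varepsilon q_0+O(\varepsilon^2)$. Lemma 1 turns it into a solution of (1.1). The expansion (1.6) follows from the formula for $q_0$, and it shows that the minimal period is $2\pi/\omega$.

We have $\nu(\varepsilon)=\nu_0(1+3\varepsilon^2/4)+\tilde\nu(\varepsilon)$, where $\tilde\nu$ and its Lipschitz constant are bounded by $\varepsilon_0^4$. So our parameter $\varepsilon$ agrees with the one in the statement up to $O(\varepsilon^3)$.

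Extend $\tilde\nu$ to $I$ with the same bounds. Then $\nu(I)$ covers $\nu_0+m_1[\varepsilon_0^2/4,\varepsilon_0^2]$ up to a set of measure $O(\varepsilon_0^4)$, and $\nu(I\setminus\mathcal E)$ has measure $O(\varepsilon_0^3)$. Taking the union over dyadic values of $\varepsilon_0$ and returning to $\omega=N\nu^{-1/2}$ gives the set $\mathcal W$. ∎

## 7. Generalizations of the results

The theorem also gives standing inertial waves, through the classical analogy between rotation and stratification [21]. Consider the three-dimensional Euler equations for a homogeneous fluid, in a frame rotating about the $z$-axis with Coriolis parameter $f>0$. Let the fluid fill a duct parallel to the $y$-axis with rectangular cross-section. For flows $(u,v,w)$ independent of $y$, with material derivative $D_t$,
$$
D_tu-fv=-p_x,\qquad D_tv+fu=0,\qquad D_tw=-p_z .
$$
Setting $b=fv+f^2x$ and replacing $p$ by $p+f^2x^2/2$ gives (1.1), with $N=f$ and with the roles of $x$ and $z$ exchanged. Hence the inertial modes with frequency above $f/2$ that satisfy (1.5) continue to analytic time-periodic Euler flows, for a set of frequencies of density one.

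Three questions are not settled here.

- If $\omega_0<N/2$, higher time harmonics are hyperbolic as well. Each has its own pair of characteristic foliations, and one change of labels cannot in general straighten all of them.
- The monotone rearrangement of our $b$ is $N^2z+O(\varepsilon^2)$. We do not prescribe it exactly.
- We make no claim about the stability of the waves.

## Appendix A1. Proof of Lemma 3

For $X=a+\xi$ with $\xi=(\xi^1,\xi^2)$ of zero time average, $E^1$ is the oscillating part of
$$
\partial_1\xi^1+\partial_2\xi^2+\{\xi^1,\xi^2\},
$$
and
$$
\partial_t^2E^2=\partial_1\ddot\xi^2-\mu\,\partial_2\ddot\xi^1+\nu\,\partial_1\xi^2+\mu\{\ddot\xi^1,\xi^1\}+\{\ddot\xi^2,\xi^2\}.
$$
On the first harmonic, the $r_-$ coordinate of $A(e_1)^{-1}E$ is the coefficient of $\cos t$ in $(\mu E^1+\partial_t^2E^2)/2\mu$.

Write $q=(q^1,q^2)\cos t$, with $q^1=F_--F_+$ and $q^2=F_++F_-$. Then $\{q^1,q^2\}=4F_+'F_-'$, and $q$ does not contribute to the quadratic terms of $E^2$. So $w_2=(w^1,w^2)\cos2t$ solves
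$$
\partial_1w^1+\partial_2w^2=-2F_+'F_-',\qquad (\mu-3)\partial_1w^2+4\mu\,\partial_2w^1=0 .
$$
Thus $w^1=(3-\mu)\partial_1\chi$ and $w^2=4\mu\,\partial_2\chi$. If $F'_\pm=\sum f_j^\pm e^{ija_\pm}$, where $f^\pm_j=f^\pm_{-j}$, then
$$
\chi=\sum_{l,j\neq0}\frac{2f_l^+f_j^-}{D(l,j)}\,e^{i(la_++ja_-)},\qquad D(l,j)=(3-\mu)(l+j)^2+4\mu(l-j)^2 .
$$

At third order, the coefficient of $\cos t$ in $\mu E^1+\partial_t^2E^2$ is, apart from the contribution of $\mathcal M_0$,
$$
m_1\partial_1q^2+\frac\mu2\big(\{q^1,w^2\}+\{w^1,q^2\}\big)+\frac32\big(\mu\{q^1,w^1\}+\{q^2,w^2\}\big).
$$
We average it along the lines $a_-=\mathrm{const}$. The brackets containing $F_-$ have the form $F_-'\,(\partial_1+\partial_2)(\cdot)$, and their average vanishes. Those containing $F_+$ add up to
$$
\Big\{F_+,\ \frac{3-\mu}2w^2-2\mu w^1\Big\}=2\mu(3-\mu)F_+'\,(\partial_2-\partial_1)^2\chi .
$$
This gives the $r_-$ coordinate of $\mathcal Q$, and the reflection $a\mapsto\hat a$ gives the other one:
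$$
\mathcal Q_\pm=\mp\frac1{2\mu}\sum_j\Big(m_1-\sum_l\Lambda(l,j)(f_l^\mp)^2\Big)f_j^\pm e^{ija_\pm},\qquad \Lambda(l,j)=\frac{16\mu(3-\mu)j^2}{D(l,j)} . \tag{A1.1}
$$

For $q_0$ the only non-zero coefficients are $f^\pm_1=f^\pm_{-1}=\pm1/2$. The inner sum is then
$$
m_j=\tfrac14\big(\Lambda(1,j)+\Lambda(-1,j)\big).
$$
For $j=1$ this equals $\mu+(3-\mu)/4$, which agrees with the value of $m_1$ chosen in Section 2. Hence $\mathcal Q(q_0)=0$.

Since $D(\pm1,j)=3(1+\mu)(1+j^2)\pm2(3-5\mu)j$ and $4-\kappa=64\mu(3-\mu)/9(1+\mu)^2>0$, we find
$$
\frac{m_j}{m_1}-1=\frac{(j^2-1)\big(2+(2-\kappa)j^2\big)}{2\big((1+j^2)^2-\kappa j^2\big)} . \tag{A1.2}
$$
By (1.5) this does not vanish for $j\ge2$, and it tends to $(2-\kappa)/2\ne0$ as $j\to\infty$.

Up to the factors $\mp1/2\mu$, the derivative of (A1.1) at $q_0$ multiplies $\delta f_j^\pm$ by $m_1-m_j$ for $|j|\ge2$. For $|j|=1$ it maps $(\delta f_1^+,\delta f_1^-)$ to $2m_1(\delta f_1^-,\delta f_1^+)$. It therefore has a bounded inverse that preserves trigonometric polynomials. ∎

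## Appendix A2. Proof of Lemma 4

By reflection it suffices to write $\lambda_-=-1-\varepsilon^2\lambda+O(\varepsilon^4)$ and to compute the average of $\lambda$ along the lines $a_-=\mathrm{const}$. With $\zeta=2\cos a_+$,
$$
T=\partial_2X-\lambda_-\partial_1X=(1+\varepsilon^2\lambda,\,1)+\varepsilon\zeta r_++\varepsilon^2(\partial_1+\partial_2)\xi_2+O(\varepsilon^3).
$$
The term containing $\xi_2$ contributes linearly to $\lambda$, with constant coefficients. Its contribution has zero average along these lines, so we omit it.

We solve $\Omega_\nu(T,\eta)=0$ with $\eta=r_-+\varepsilon(v_1,v_2)\cos2t+O(\varepsilon^2)$. At order $\varepsilon$,
$$
v_2-v_1=\zeta,\qquad 4\mu v_1+(3-\mu)v_2=0,
$$
so that
$$
v_1=-\frac{(3-\mu)\zeta}{3(1+\mu)},\qquad v_2=\frac{4\mu\zeta}{3(1+\mu)} .
$$
Let $(y_1,y_2)\cos t$ be the first harmonic of the next term of $\eta$. At order $\varepsilon^2$ the first harmonic of the equation gives
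$$
\lambda+y_2-y_1-\tfrac12\zeta(v_1+v_2)=0,\qquad \mu\lambda+\mu(y_1-y_2)-m_1+\tfrac32\zeta(v_2-\mu v_1)=0 .
$$
Eliminating $y_1-y_2$,
$$
2\mu\lambda=m_1-\frac{4\mu(3-\mu)}{3(1+\mu)}\,\zeta^2 .
$$
The average of $\zeta^2$ is $2$, and $8\mu(3-\mu)/3(1+\mu)=m_1(4-\kappa)/2$. So the average of $\lambda$ is $m_1(\kappa-2)/4\mu$. ∎
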